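# Invariant measures and the singular integration by parts formula for the $P(\varphi)_2$ Euclidean QFT on the plane

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that the invariant measures of the $P(\varphi)_2$ stochastic quantization equation on $\mathbb R^2$ are exactly the $P(\varphi)_2$ Gibbs measures, and that all of them are translation invariant. Here $P$ is any polynomial of even degree at least four with positive leading coefficient, so phases may coexist. No growth or symmetry condition is imposed on the measures. Following De Vecchi, Gubinelli and Turra, we work with measures that have a regular coupling with the Gaussian free field (GFF). The main step shows that, for such measures, the stationary Fokker–Planck–Kolmogorov equation implies the renormalized integration by parts (IbP) formula.

**A.M.S. subject classification:** 60H17, 81T08, 81S20, 82B26

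# Table of contents

1. Introduction
2. Formulation of the problem
3. Symmetry of solutions
4. Stationary solutions via Dirichlet forms
5. Translation invariance via rotations of the free field

Appendix A. Local estimates for the remainder equation

# 1 Introduction

A Euclidean quantum field theory (QFT) with action $S$ is meant to be the probability measure $e^{-S(\varphi)}\mathrm d\varphi$ on a space of distributions. In infinite volume there are three classical ways to turn this expression into an equation. One can prescribe the conditional laws in bounded regions, which defines the Gibbs measures of Guerra, Rosen and Simon [GRS75]. One can prescribe the logarithmic derivative, which gives an IbP formula, or Euclidean Dyson–Schwinger equation. Or one can require invariance under the Langevin dynamics of $S$, as in stochastic quantization [PW81]. When phases coexist each equation has several solutions, and one would like to know that the three sets of solutions agree.

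The hard part is to show that an invariant measure is Gibbs. For stochastic Ising models in one and two dimensions this was proved by Holley and Stroock [HS77], without assuming translation invariance. Fritz [Fri82] and Bogachev, Röckner and Wang [BRW04] extended the result to lattice diffusions.

In the continuum, most results start from a given measure. Albeverio and Röckner [AR91] attach a symmetric diffusion to a $P(\varphi)_2$ measure; see [AKR97] for its ergodicity, [RZZ17] for its identification with the pathwise solution, and [Nag26] for its generator. IbP formulas and Gibbs measures on the line are compared in [BDV26]. Mourrat and Weber [MW17], building on [DD03], constructed the $\varphi^4_2$ dynamics on the plane without reference to a measure. Bauerschmidt, Dagallier and Weber [BDW25] proved that it has one invariant measure in the high temperature phase. They also state the expectation that Gibbs and invariant measures coincide in two dimensions. Duch, Hairer, Yi and Zhao [DHYZ25] raise the same question and regard the implication from invariant to Gibbs as the harder one.

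We settle this problem for all polynomial interactions and all couplings. We also prove that no $P(\varphi)_2$ Gibbs measure breaks translation symmetry, so that there are no interface states. This is the continuum counterpart of the translation invariance proved by Aizenman [Aiz80] and Higuchi [Hig81] for the planar Ising model, and in [CDIV14] for Potts models. To our knowledge both statements were open, already for $\varphi^4_2$ at low temperature.

We now describe the setting. Let $P$ be a polynomial of even degree $q\ge4$ with positive leading coefficient. Put $A=1-\Delta$ and $C=A^{-1}$, and let $\gamma$ be the GFF with covariance $C$. The drift and the generator are

$$B(\varphi)=A\varphi+N(\varphi),\qquad N(\varphi)={:}P'(\varphi){:},\qquad \mathcal LF=\operatorname{tr}\nabla^2F-\langle B,\nabla F\rangle ,$$

with Wick powers as in Section 2.1. The stochastic quantization equation is

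$$\mathrm d\Phi=-B(\Phi)\,\mathrm dt+\sqrt2\,\mathrm dW, \tag{1.1}$$

where $W$ is a cylindrical Wiener process on $L^2(\mathbb R^2)$.

The drift $B$ has no meaning under a general measure. The key idea of De Vecchi, Gubinelli and Turra [DGT22] is to pose singular equations for measures in a class defined by a coupling with the GFF. We use the following version. Let $\mathcal M$ be the set of laws on $\mathcal D'(\mathbb R^2)$ of fields $\varphi=Z+v$ such that

$$Z\sim\gamma,\qquad \sup_{x\in\mathbb R^2}\mathbb E\|v\|_{C^1(D(x,1))}^p<\infty\quad\text{for all }p<\infty . \tag{1.2}$$

Here $D(x,r)$ is the open disc, and the dependence between $Z$ and $v$ is arbitrary.

**Problem A.** *Find $\mu\in\mathcal M$ solving the Fokker–Planck–Kolmogorov equation: $\int\mathcal LF\,\mathrm d\mu=0$ for all $F\in\mathrm{Cyl}$.*

**Problem B.** *Find $\mu\in\mathcal M$ satisfying the IbP formula*

$$\int\partial_fF\,\mathrm d\mu=\int F\,\langle B,f\rangle\,\mathrm d\mu\qquad\text{for all }F\in\mathrm{Cyl},\ f\in C_c^\infty(\mathbb R^2). \tag{1.3}$$

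Gibbs measures and stationary solutions are defined in Section 2.2. Neither definition involves a condition at infinity.

**Theorem 1.1.** *For a probability measure $\mu$ on $\mathcal D'(\mathbb R^2)$ the following are equivalent:*

i. *$\mu$ is the marginal of a stationary solution to (1.1);*

ii. *$\mu$ solves Problem A;*

iii. *$\mu$ solves Problem B;*

iv. *$\mu$ is a Gibbs measure;*

v. *$\mu$ is the marginal of a reversible stationary solution to (1.1).*

**Theorem 1.2.** *Every measure with these properties is invariant under all translations of $\mathbb R^2$.*

**Corollary 1.3.** *Let $P(x)=\lambda x^4/4+rx^2/2$ with $\lambda>0$ and $r\in\mathbb R$. The invariant measures of the Markov semigroup of [MW17] are exactly the Gibbs measures, and they are reversible and translation invariant. In the high temperature phase of [BDW25] there is exactly one Gibbs measure.*

Uniqueness among regular Gibbs measures at weak coupling goes back to [AHZ89]. Our theorems do not count the phases at low temperature.

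The interaction in [DGT22] is convex, and the coupling is used there to prove uniqueness. Here uniqueness fails, and we use the coupling to localize entropy. The recursion over discs in Section 3.1 is that of [HS77], and testing the equation with the logarithm of a density is as in [BR95]. The new difficulty is that restriction to a disc creates an entropy flux concentrated on a circle, while the drift is not square integrable anywhere. We therefore observe the field through white noise, with a precision that blows up at the edge of the disc like the inverse square of the distance. Observations of constant precision are familiar from stochastic localization [EM22] and the Polchinski flow [BD24].

Theorem 1.2 follows the Mermin–Wagner strategy used for particle systems in [FP81, Ric07]. A slowly varying translation makes the GFF singular with respect to itself, so we replace it by the orthogonal factor of its polar decomposition.

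## Plan of the paper

Section 2 contains the definitions and shows that Problem B is the Gibbs property within $\mathcal M$. Section 3 proves that Problem A implies Problem B. Section 4 deals with the dynamics and completes the proof of Theorem 1.1. Section 5 proves Theorem 1.2 and Corollary 1.3. A deterministic estimate is deferred to Appendix A.

## Notation

The brackets $\langle\cdot,\cdot\rangle$ denote the $L^2$ product and its extensions by duality, and $\|\cdot\|$ is the $L^2$ norm. We set $\|f\|_{H^{\pm1}}^2=\langle f,A^{\pm1}f\rangle$ and $D_n=D(0,n)$. A *domain* is an open disc or an open square. Relative entropy is denoted by $\mathrm{Ent}$, and $\lesssim$ hides a constant factor.

For $U$ open, $\mathrm{Cyl}(U)$ consists of the functions $\tilde F(\varphi(f_1),\dots,\varphi(f_k))$ with $\tilde F\in C_b^\infty$ and $f_i\in C_c^\infty(U)$. It generates the $\sigma$-field $\mathcal F_U$. We write $\mathrm{Cyl}=\mathrm{Cyl}(\mathbb R^2)$ and $\mathcal F^D=\mathcal F_{\mathbb R^2\setminus\bar D}$. The gradient $\nabla F$ is taken in $L^2$, and $\partial_fF=\langle\nabla F,f\rangle$.

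# 2 Formulation of the problem

## 2.1 A priori deductions from the coupling

Fix $\kappa=1/q$, and let $\|a\|_x$ be the $C^{-\kappa}$ norm of $a$ on $D(x,3)$. For a polynomial $Q$ and $c\ge0$ put $Q(\cdot\,;c)=e^{-c\partial^2/2}Q$. Let $\varphi_k$ be the convolution of $\varphi$ with a compactly supported mollifier at scale $2^{-k}$, and let $c_k$ be its variance under $\gamma$.

Let $\mathfrak X$ be the set of $\varphi$ for which $Q(\varphi_k;c_k)$ converges in $C^{-\kappa}_{\rm loc}$ for every $Q$, and call the limit ${:}Q(\varphi){:}$. It is standard that $\gamma(\mathfrak X)=1$ and that $\|{:}Q(\varphi){:}\|_x$ has all moments under $\gamma$ [DD03, MW17].

Multiplication is continuous on $C^{-\kappa}\times C^\alpha$ for $\alpha>\kappa$. Hence, for $\varphi\in\mathfrak X$ and $v\in C^{1/2}_{\rm loc}$, we have $\varphi+v\in\mathfrak X$ and

$${:}Q(\varphi+v){:}=\sum_j\frac{v^j}{j!}\,{:}Q^{(j)}(\varphi){:}\,. \tag{2.1}$$

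So every $\mu\in\mathcal M$ is carried by $\mathfrak X$. For all $p<\infty$, and for $g$ supported in a fixed compact set, it satisfies

$$\sup_x\int\|{:}Q(\varphi){:}\|_x^p\,\mathrm d\mu<\infty,\qquad \|\varphi(g)\|_{L^p(\mu)}\lesssim\|g\|_{H^{-1}}. \tag{2.2}$$

A Littlewood–Paley decomposition gives, for $g$ supported in $D(x,1)$,

$$|\langle a,g\rangle|\lesssim\|a\|_x\,\|g\|_{L^1}^{1-\kappa}\|g\|_{BV}^{\kappa}. \tag{2.3}$$

Thus $1_Da\in H^{-1}$ for every domain $D$ and $a\in C^{-\kappa}_{\rm loc}$, and $1_Da$ is a weak limit of $\eta a$ with $\eta\in C_c^\infty(D)$. We set $V_D(\varphi)=\langle{:}P(\varphi){:},1_D\rangle$. By Nelson's estimate, $e^{-V_D}\in L^p(\gamma)$ for all $p<\infty$ [Sim74].

## 2.2 Gibbs measures and stationary solutions

We recall the Markov property of $\gamma$ [Sim74]. For a domain $D$, choose an orthonormal basis $(e_j)\subset C_c^\infty(D)$ of $H_0^1(D)$, and put

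$$\xi_j=\varphi(Ae_j),\qquad h=\varphi-\sum_j\xi_je_j . \tag{2.4}$$

Under $\gamma$ the $\xi_j$ are independent standard Gaussians, and the series converges in $H^{-1}$ to the Dirichlet GFF. The field $h$ is independent of the $\xi_j$, solves $Ah=0$ in $D$, and generates $\mathcal F^D$ up to null sets. By the zero–one law, a function is therefore $\mathcal F^D$-measurable modulo $\gamma$ if and only if each shift by $f\in C_c^\infty(D)$ leaves it unchanged $\gamma$-almost surely.

**Definition 2.1** (cf. [GRS75])**.** *A probability measure $\mu$ is* Gibbs *if, for every domain $D$,*

$$\mu=g_D\,e^{-V_D}\gamma\quad\text{on }\mathcal F_D,$$

*where $g_D\ge0$ is $\mathcal F_D$-measurable and is also $\mathcal F^D$-measurable modulo $\gamma$.*

Using the definition in larger and larger domains gives the Dobrushin–Lanford–Ruelle equations: for bounded $\mathcal F_D$-measurable $F$,

$$\mu(F\mid\mathcal F^D)=\pi_DF:=\frac{\gamma(Fe^{-V_D}\mid\mathcal F^D)}{\gamma(e^{-V_D}\mid\mathcal F^D)}. \tag{2.5}$$

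We fix a version of $\pi_DF$ that depends only on the field in a bounded collar outside $\bar D$. It then serves for all Gibbs measures.

**Definition 2.2.** *Let $W$ be a cylindrical Wiener process on a filtered probability space. Let $Z$ be an adapted solution of $\mathrm dZ=-AZ\,\mathrm dt+\sqrt2\,\mathrm dW$ with $Z_0\sim\gamma$. A* stationary solution *to (1.1) with marginal $\mu$ is an adapted process $\Phi=Z+v$ such that*

$$v\in C((0,\infty);C^1_{\rm loc}),\qquad(\partial_t+A)v=-N(Z+v),\qquad\Phi_t\sim\mu\ \text{ for all }t>0.$$

*It is* reversible *if $(\Phi_s,\Phi_t)$ and $(\Phi_t,\Phi_s)$ have the same law for all $s,t>0$.*

## 2.3 Reformulation of Problem B

**Theorem 2.3.** *A measure $\mu\in\mathcal M$ solves Problem B if and only if it is Gibbs.*

**Proof.** *Step 1.* For $f\in C_c^\infty(D)$ and $\varphi\in\mathfrak X$ let

$$\Lambda_f(\varphi)=\varphi(Af)+\tfrac12\langle f,Af\rangle+V_D(\varphi+f)-V_D(\varphi).$$

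By (2.1), $\Lambda_{tf}(\varphi)$ is a polynomial in $t$ with derivative $\langle B(\varphi+tf),f\rangle$. Disintegrate $\mu$ along the lines $\varphi+\mathbb Rf$. Since $\langle B,f\rangle\in L^1(\mu)$, formula (1.3) holds if and only if the conditional laws have densities proportional to $e^{-\Lambda_{tf}(\varphi)}$ (see [Bog10, Chapter 3]). Hence Problem B is equivalent to

$$\int F(\varphi-f)\,\mathrm d\mu=\int Fe^{-\Lambda_f}\,\mathrm d\mu\qquad\text{for all }f\text{ and all bounded }F. \tag{2.6}$$

A Gibbs measure satisfies (2.6) by the Cameron–Martin formula. Conversely, suppose that (2.6) holds and that $\mu=\varrho\gamma$ on $\mathcal F_D$. The same formula shows that $\varrho e^{V_D}$ is invariant under shifts by $C_c^\infty(D)$, which is the Gibbs property. It remains to deduce local absolute continuity from (1.3).

*Step 2.* By the coupling, the series in (2.4) also converges $\mu$-almost surely, and $Ah=0$ in $D$. Let $\eta=(h(f_1),\dots,h(f_l))$. Each $h(f_i)$ is a limit of linear cylinder functions whose derivatives along $e_1,\dots,e_k$ vanish. Thus (1.3) gives

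$$\mathbb E[\partial_j\tilde F(\xi_1,\dots,\xi_k,\eta)]=\mathbb E\big[\tilde F(\xi_1,\dots,\xi_k,\eta)\,(\xi_j+\langle N,e_j\rangle)\big],\qquad j\le k.$$

Given $\eta$, the law of $(\xi_j)_{j\le k}$ therefore has a density with respect to the standard Gaussian, with logarithmic derivatives $-\mathbb E[\langle N,e_j\rangle\mid\xi_1,\dots,\xi_k,\eta]$. By the Gaussian logarithmic Sobolev inequality, its mean relative entropy is at most $\frac12\mathbb E\sum_j\langle N,e_j\rangle^2$. This bound is finite by (2.2) and does not depend on $k,l$.

So the law of $((\xi_j)_j,h)$ is absolutely continuous with respect to $\mathcal N(0,1)^{\otimes\mathbb N}\otimes\mathrm{Law}(h)$. Under the latter, as under $\gamma$, the field is a Dirichlet GFF plus an independent field that is smooth in $D$. By the Cameron–Martin theorem any two such laws are equivalent on $\mathcal F_{D'}$ for $D'\Subset D$. Hence $\mu\ll\gamma$ on $\mathcal F_{D'}$, and $D$ was arbitrary. □

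# 3 Symmetry of solutions

In this section $\mu$ solves Problem A, and $\varphi=Z+v$ is a coupling as in (1.2). Constants may depend on this coupling. They never depend on the parameter $T$ below, and they depend on $n$ only where we write $\lesssim_n$.

**Theorem 3.1.** *The measure $\mu$ solves Problem B.*

## 3.1 Proof that Problem A implies Problem B

Fix $n\ge1$, and write $D=D_n$ and $d=|x|-n$. Choose two smooth functions:

- a nonincreasing $\sigma:(0,\infty)\to[0,\infty)$ with $\sigma(d)=5/d$ for $d\le\frac14$ and $\sigma(d)=0$ for $d\ge\frac12$;
- a concave $\vartheta:[0,\infty)\to[0,1]$ with $\vartheta(y)=y$ for $y\le\frac12$ and $\vartheta(y)=1$ for $y\ge\frac32$.

For $T\ge T_0=1600$ define

$$s_T=\sqrt T\ \text{ on }\bar D,\qquad s_T=\sqrt T\,\vartheta\big(\sigma(d)/\sqrt T\big)\ \text{ outside }\bar D,\qquad\tau_T=s_T^2 .$$

These functions lie in $C_c^\infty(D_{n+1})$. We often omit the index $T$. Let $\theta\ge0$ be a fixed smooth function of $d$, supported in $0<d<1$ and equal to $1$ for $\frac14\le d\le\frac12$. Then

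$$s\lesssim\frac1d\ \text{ outside }\bar D,\qquad|\nabla s|^2\le\tfrac14s^4+c_1\theta s,\qquad0\le\dot\tau:=\partial_T\tau\le1_{\{\tau\ge T/4\}}. \tag{3.1}$$

To check the second bound for $d\le\frac14$, note that $\sigma\le\frac32s$ wherever $\nabla s\ne0$, so $|\nabla s|\le\sigma^2/5\le s^2/2$. For $d\ge\frac14$ we have $s=\sigma$, and $\sigma'^2\lesssim\sigma$ there because $\sigma$ is smooth and nonnegative. The third bound follows from $\dot\tau=\vartheta(y)(\vartheta(y)-y\vartheta'(y))$ with $y=\sigma/\sqrt T$.

Take a white noise on $\mathbb R^2\times(0,\infty)$, independent of $(Z,v)$. Let $\zeta_T(f)$ be its integral against $f(x)1_{\{t<\tau_T(x)\}}$. Then $\zeta_T$ has covariance operator $\tau_T$ and independent increments in $T$. The *observed field* is

$$Y_T=\tau_T\varphi+\zeta_T .$$

Let $(\mathcal Y_T)$ be its filtration. For $t\le T$, the field $Y_t-(\tau_t/\tau_T)Y_T$ is independent of $(Z,v,\zeta_T)$. So conditioning a function of $(Z,v)$ on $\mathcal Y_T$ is the same as conditioning it on $Y_T$. Since $Y_T/T\to\varphi$ on $D$, the restriction of $\varphi$ to $D$ is $\mathcal Y_\infty$-measurable.

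For $G\in\mathrm{Cyl}$, the average over the noise $\bar G(\varphi)=\mathbb E_\zeta G(Y)$ belongs to $\mathrm{Cyl}(D_{n+1})$. Gaussian integration by parts gives

$$\nabla\bar G=\mathbb E_\zeta[\tau\nabla G(Y)],\qquad\partial_f\bar G=\mathbb E_\zeta[G(Y)\zeta(f)],\qquad\operatorname{tr}\nabla^2\bar G=\mathbb E_\zeta\langle\zeta,\tau\nabla G(Y)\rangle . \tag{3.2}$$

Let $\mathcal G_T$ be the closure of $\{\tau\nabla G(Y):G\in\mathrm{Cyl}\}$ in $L^2(\Omega;H^1)$, and put $\beta_T=\mathbb E[B(\varphi)-\zeta_T\mid Y_T]$.

**Proposition 3.2.** *There are a constant $c_0$, independent of $n$, and fields $X_T\in\mathcal G_T$ such that*

i. *$\limsup_{T\to\infty}\mathbb E\|X_T\|^2\le c_0n$;*

ii. *$\langle\beta_T-X_T,f\rangle\to0$ in $L^1(\Omega)$ as $T\to\infty$, for every $f\in C_c^\infty(D)$.*

The proposition is proved in Section 3.2. We first deduce the theorem from it.

**Proof of Theorem 3.1.** *Step 1. The defect in (1.3) is locally square integrable.* Let $F\in\mathrm{Cyl}(D)$ and $f\in C_c^\infty(D)$. Since $\tau=T$ on $D$, (3.2) gives

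$$\mathbb E[F(Y/T)\langle\beta_T,f\rangle]=\mathbb E\big[F(Y/T)\langle B,f\rangle-(\partial_fF)(Y/T)\big].$$

Let $T\to\infty$ along a sequence for which $X_T$ converges weakly in $L^2(\Omega\times\mathbb R^2)$, and condition the limit on $\varphi|_D$. By Proposition 3.2 we obtain an $\mathcal F_{D_n}$-measurable field $b_n$, with values in $L^2(D_n)$, such that

$$\mathbb E[F\langle B,f\rangle-\partial_fF]=\mathbb E[F\langle b_n,f\rangle],\qquad I_n:=\mathbb E\|b_n\|^2\le c_0n. \tag{3.3}$$

This holds for every $n$. By (3.3), $b_n=\mathbb E[b_{n+1}\mid\mathcal F_{D_n}]$ on $D_n$, and therefore

$$\mathbb E\|1_{D_{n+1}\setminus D_n}b_{n+1}\|^2\le I_{n+1}-I_n. \tag{3.4}$$

*Step 2. A recursion.* By (3.2), (3.3) and Problem A,

$$\mathbb E\langle b_{n+1},\tau\nabla G(Y)\rangle=\mathbb E\langle b_{n+1},\nabla\bar G\rangle=-\mathbb E[\mathcal L\bar G]=0.$$

Hence $\mathbb E\langle b_{n+1},X_T\rangle=0$.

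The same formulas give $\mathbb E[G(Y)\langle b_{n+1},f\rangle]=\mathbb E[G(Y)\langle\beta_T,f\rangle]$. Thus $\beta_T=\mathbb E[b_{n+1}\mid\mathcal Y_T]$ on $D_{n+1}$, and $\beta_T$ converges there in $L^2$ to $\beta_\infty=\mathbb E[b_{n+1}\mid\mathcal Y_\infty]$. By Proposition 3.2, $X_T-\beta_T\to0$ weakly in $L^2(\Omega\times D)$. It follows that

$$\lim_{T\to\infty}\mathbb E\langle1_Db_{n+1},X_T\rangle=\mathbb E\|1_D\beta_\infty\|^2\ge I_n,$$

because $\varphi|_D$ is $\mathcal Y_\infty$-measurable. The contribution of $D_{n+1}\setminus D_n$ must cancel this one. The Cauchy–Schwarz inequality and (3.4) give

$$I_n^2\le c_0n\,(I_{n+1}-I_n).$$

*Step 3.* Suppose that $I_{n_0}>0$. For $n\ge n_0$ the recursion and (3.3) yield

$$\frac1{I_n}-\frac1{I_{n+1}}\ge\frac1{c_0n+I_n}\ge\frac1{2c_0n}.$$

The left side is summable and the right side is not. Hence every $b_n$ vanishes, and (3.3) becomes (1.3). □

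## 3.2 Analysis of the observed field

Let $R=(A+\tau)^{-1}$. As operators on $L^2$, we have $(A+T)^{-1}\le R\le C$ and $sRs\le1$. Moreover $R\tau$ has a nonnegative kernel of mass at most one. Put

$$m=RY,\qquad u=\mathbb E[\varphi\mid Y]-m .$$

Let $Y^0=\tau Z+\zeta$ and $m^0=RY^0$, so that $m=m^0+R\tau v$. A covariance computation shows that $Z-m^0$ is independent of $Y^0$ and has covariance $R$. Thus $m^0(x)$ is Gaussian with variance

$$c(x)=(C-R)(x,x)\le\frac1{4\pi}\log(1+T).$$

By Jensen's inequality, $R\tau v(x)$ has moments bounded uniformly in $x,n,T$. For $Q$ of degree at most $q$ and $p<\infty$ we obtain

$$\sup_x\|Q(m(x);c(x))\|_{L^p(\Omega)}\lesssim(\log T)^q, \tag{3.5}$$

and the same holds for $m^0$. We write $N_T=P'(m;c)$ and

$$w=u+R(1_DN_T).$$

The field in Proposition 3.2 will be $X_T=\tau w$.

**Lemma 3.3.** *We have $u\in L^2(\Omega;H^1_{\rm loc})$, and $\tau u$ and $\tau w$ belong to $\mathcal G_T$. Moreover,*

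$$\mathbb E\langle(A+\tau)u+N,X\rangle=0\qquad\text{for all }X\in\mathcal G_T. \tag{3.6}$$

**Proof.** *Step 1.* Apply the Cameron–Martin formula conditionally on $(Z,v)$. It shows that the law of $(Z,Y)$ has entropy at most $\frac12\mathbb E\|sv\|^2$ relative to that of $(Z,Y^0)$. Let $f$ be a measurable function of the observation with finitely many values in $C_c^\infty$. By independence,

$$\mathbb E\exp\big(\langle Z-m^0,f(Y^0)\rangle-\tfrac12\langle f(Y^0),Rf(Y^0)\rangle\big)=1.$$

The entropy inequality and $R\le C$ give

$$\mathbb E\langle Z-m,f(Y)\rangle\le\tfrac12\mathbb E\|f(Y)\|_{H^{-1}}^2+\tfrac12\mathbb E\|sv\|^2 .$$

By duality, $\mathbb E[Z-m\mid Y]\in L^2(\Omega;H^1)$. Adding $\mathbb E[v\mid Y]$ proves the first claim.

By (3.2), Problem A for $\bar G$ reads $\mathbb E\langle B-\zeta,\tau\nabla G(Y)\rangle=0$. Since

$$B-\zeta=(A+\tau)(\varphi-m)+N, \tag{3.7}$$

conditioning on $Y$ gives (3.6) for $X=\tau\nabla G(Y)$. The general case follows by continuity.

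*Step 2.* The operator $C\tau$ is compact, self-adjoint and nonnegative on $H^1$. Let $(a_j)$ be a complete orthonormal family of eigenfunctions for its positive eigenvalues $\lambda_j$. They are smooth, and $\tau a_j=\lambda_jAa_j$. Let $\Pi_k$ be the orthogonal projection onto the span of $a_1,\dots,a_k$. Then $\tau\Pi_kg\to\tau g$ in $H^1$ for every $g\in H^1$.

In particular, by (2.2), the variables

$$y_j=Y(a_j)=\lambda_j\varphi(Aa_j)+\zeta(a_j)$$

generate the same $\sigma$-field as $Y$, up to null sets. The $\zeta(a_j)$ are independent with variances $\lambda_j$, and $m(Aa_j)=y_j/(1+\lambda_j)$.

If $G$ is a smooth function of $y_1,\dots,y_k$ with square integrable derivatives, then $\tau\nabla G=\tau\sum_j\partial_jG\,a_j$ belongs to $\mathcal G_T$. To see this, truncate first the values of $G$ and then its support.

Let $\varrho_k$ be the density of $(y_j)_{j\le k}$ with respect to $\bigotimes_{j\le k}\mathcal N(0,\lambda_j+\lambda_j^2)$. It is smooth and positive. Differentiating the Gaussian convolution gives

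$$\partial_j\log\varrho_k=\mathbb E[\varphi(Aa_j)\mid y_1,\dots,y_k]-\frac{y_j}{1+\lambda_j}=\mathbb E[u(Aa_j)\mid y_1,\dots,y_k].$$

Take $\chi\in C_c^\infty$ equal to $1$ on $D_{n+1}$. Then $\nabla\log\varrho_k=\mathbb E[\Pi_k(\chi u)\mid y_1,\dots,y_k]$. By martingale convergence, $\tau\nabla\log\varrho_k\to\tau u$ in $L^2(\Omega;H^1)$. Thus $\tau u\in\mathcal G_T$.

*Step 3.* Let $m^{(k)}=\sum_{j\le k}y_ja_j/(1+\lambda_j)$ and $G_k=\int_DP(m^{(k)};c)\,\mathrm dx$. Then

$$\nabla G_k=\Pi_kR\big(1_DP'(m^{(k)};c)\big).$$

We have $m^{(k)}\to m$ in $L^p(\Omega\times D)$ for every $p<\infty$. Indeed, the part coming from $Y^0$ is a series of independent Gaussians with total variance $c(x)$. The other part is $\Pi_kR\tau v$, which converges to $R\tau v$ in $H^1$. Hence $\tau R(1_DN_T)\in\mathcal G_T$. □

The natural energy norm is $[\psi]^2=\|\psi\|_{H^1}^2+\|s\psi\|^2$.

**Lemma 3.4.** *We have $\mathbb E\|\tau u\|^2\lesssim_nT$. Moreover, $\psi=sw$ satisfies, as $T\to\infty$,*

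$$\mathbb E\big([\psi]^2\big)\lesssim\big(\sqrt n+o(1)\big)\,\mathbb E\big([\psi]^2\big)^{1/2}+\big|\mathbb E\langle N-1_DN_T,s\psi\rangle\big| . \tag{3.8}$$

**Proof.** Take $X=\tau w$ in (3.6), and use $\langle Aw,s^2w\rangle=\|sw\|_{H^1}^2-\|w\nabla s\|^2$. This gives

$$\mathbb E\big([\psi]^2\big)=\mathbb E\|w\nabla s\|^2-\mathbb E\langle N-1_DN_T,s\psi\rangle .$$

All terms are finite by Lemma 3.3. By (3.1),

$$\|w\nabla s\|^2\le\tfrac14\|s\psi\|^2+c_1\|\psi\|_{H^1}\|\theta w\|_{H^{-1}}.$$

Now $u$ is the conditional expectation of $(Z-m^0)+(v-R\tau v)$, and the support of $\theta$ has area of order $n$. Therefore

$$\mathbb E\|\theta u\|_{H^{-1}}^2\lesssim\operatorname{tr}(C\theta C\theta)+\mathbb E\|\theta(v-R\tau v)\|^2\lesssim n .$$

Also $\|w-u\|\le T^{-1/2}\|1_DN_T\|$, which tends to zero in $L^2(\Omega)$ by (3.5). This proves (3.8).

The choice $X=\tau u$ gives (3.8) for $\psi=su$, without the terms $1_DN_T$ and $o(1)$. By (3.1) we have $\|s\psi\|_{H^1}\lesssim\sqrt T[\psi]$. So $|\langle N,s\psi\rangle|\lesssim\sqrt T\|\chi N\|_{H^{-1}}[\psi]$, and the first claim follows. □

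It remains to estimate the last term of (3.8), first inside $D$ and then outside. Let

$$r_T=\mathbb E[1_DN\mid Y_T]-1_DN_T,\qquad\|r_T\|_*=\sup_{[\psi]\le1}|\langle r_T,s\psi\rangle| .$$

**Lemma 3.5.** *For fixed $n$, both $\|r_T\|_{L^{9/5}(\Omega\times D)}$ and $\mathbb E\|r_T\|_*^2$ tend to zero as $T\to\infty$.*

**Proof.** *Step 1.* We show that $\langle N_T,f\rangle\to\langle N,f\rangle$ in $L^1(\Omega)$ for $f\in C_c^\infty(D)$. Expand

$$N_T=\sum_j\frac{(R\tau v)^j}{j!}\,P^{(j+1)}(m^0;c).$$

On $D$ we have $v-R\tau v=RA(\chi v)$, whose $L^2(D)$ norm is at most $T^{-1/2}\|\chi v\|_{H^1}$. By (3.5) we may therefore replace $R\tau v$ by $v$.

Next, $Q(m^0;c)=\mathbb E[{:}Q(Z){:}\mid Y^0_t,\ t\le T]$. After multiplication by a cutoff in $C_c^\infty(D)$, this martingale converges in $L^2(\Omega;H^{-1})$ to ${:}Q(Z){:}$ times the cutoff. Since $v^jf\in L^2(\Omega;H^1)$, the claim follows from (2.1).

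*Step 2.* For fixed $x$, the process $m_t(x)$ is a semimartingale in the filtration generated by $(Z,v)$ and the noise. It satisfies

$$\mathrm dm_t=R_t\dot\tau_t(\varphi-m_t)\,\mathrm dt+R_t\,\mathrm d\zeta_t,\qquad\mathrm d\langle m(x)\rangle_t=(R_t\dot\tau_tR_t)(x,x)\,\mathrm dt=\mathrm dc_t(x).$$

The second order term in Itô's formula cancels the variation of the Wick constant, so $\mathrm dN_t=P''(m_t;c_t)\,\mathrm dm_t$. Conditioning first on $\mathcal Y_t$ and then on $\mathcal Y_T$, we get

$$\mathbb E[N_{T'}-N_T\mid\mathcal Y_T]=\int_T^{T'}\mathbb E\big[P''(m_t;c_t)\,R_t\dot\tau_tu_t\mid\mathcal Y_T\big]\,\mathrm dt .$$

By $sRs\le1$ and (3.1),

$$\|1_DR_t\dot\tau_tu_t\|\le t^{-1/2}\|s_t^{-1}\dot\tau_tu_t\|\le8t^{-2}\|\tau_tu_t\| .$$

By Lemma 3.4, (3.5) and Hölder's inequality, the integrand has norm $\lesssim_nt^{-3/2}(\log t)^q$ in $L^{9/5}(\Omega\times D)$. Let $T'\to\infty$. Step 1 identifies the limit with $r_T$ inside $D$, and $r_T$ has no part on $\partial D$ by the remark after (2.3). Hence

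$$\|r_T\|_{L^{9/5}(\Omega\times D)}\lesssim_nT^{-1/2}(\log T)^q .$$

*Step 3.* The Gagliardo–Nirenberg inequality gives

$$\|s\psi\|_{L^{9/4}(D)}\lesssim_n\sqrt T\,\|\psi\|_{L^2(D)}^{8/9}\|\psi\|_{H^1}^{1/9}\le T^{1/18}[\psi].$$

So the random variable $\|r_T\|_*$ has $L^{9/5}(\Omega)$ norm $\lesssim_nT^{-2/5}$. We also have $\|r_T\|_*\le\sqrt T\|r_T\|_{H^{-1}}$, so its $L^4(\Omega)$ norm is $\lesssim_nT$ by (2.2) and (3.5). Interpolating with weights $\frac9{11}$ and $\frac2{11}$ bounds its $L^2(\Omega)$ norm by a multiple of $T^{-8/55}$. □

**Lemma 3.6.** *There is a random variable $\Xi$ with $\mathbb E\,\Xi^2\lesssim n$ such that $|\langle N,1_{D^c}s\psi\rangle|\le\Xi\,[\psi]$ for all $\psi\in H^1$ and $T\ge T_0$.*

**Proof.** Put $g=s\psi$ and $\Gamma=|s\psi|+|\nabla\psi|+|\psi|$. By (3.1), $|g|+d|\nabla g|\lesssim\Gamma$ where $0<d<1$.

Take a partition of unity $(\eta_{z,j})_{z\in\mathbb Z^2,\,j\ge0}$ of this annulus, with $\eta_{z,j}$ supported in $D(z,1)\cap\{2^{-j-1}<d<2^{-j+1}\}$ and $|\nabla\eta_{z,j}|\lesssim2^j$. These supports have area $\lesssim2^{-j}$, so

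$$\|\eta_{z,j}g\|_{L^1}\lesssim2^{-j/2}\|\Gamma\|_{L^2(D(z,1))},\qquad\|\eta_{z,j}g\|_{BV}\lesssim2^{j/2}\|\Gamma\|_{L^2(D(z,1))}.$$

By (2.3),

$$|\langle N,\eta_{z,j}g\rangle|\lesssim2^{-j(1/2-\kappa)}\|N\|_z\|\Gamma\|_{L^2(D(z,1))}.$$

Sum over $j$, and apply the Cauchy–Schwarz inequality to the $O(n)$ relevant values of $z$. The claim holds with $\Xi^2$ a multiple of $\sum_z\|N\|_z^2$, by (2.2). □

**Proof of Proposition 3.2.** Let $\psi=sw$ and $X_T=\tau w=s\psi$, which lies in $\mathcal G_T$ by Lemma 3.3. Since $\psi$ is a function of $Y$,

$$|\mathbb E\langle N-1_DN_T,s\psi\rangle|\le\mathbb E\big((\|r_T\|_*+\Xi)[\psi]\big).$$

Inserting Lemmas 3.5 and 3.6 in (3.8) gives $\limsup_T\mathbb E([\psi]^2)\lesssim n$. This proves point i.

By (3.7), on $D$ we have

$$\beta_T=(A+\tau)w+r_T=X_T+T^{-1}AX_T+r_T .$$

Point ii follows from point i and Lemma 3.5. □

# 4 Stationary solutions via Dirichlet forms

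## 4.1 The coupling produced by the dynamics

The Wick powers of the process $Z$ in Definition 2.2 have versions in $C([0,\infty);C^{-\kappa}_{\rm loc})$ whose local norms have all moments [MW17]. Their law is translation invariant. By (2.1), the equation for $v$ has the form treated in Lemma A.1. Hence, whenever it holds on $(0,\infty)\times D(x,3)$,

$$\mathbb E\sup_{t-1\le t'\le t}\|v_{t'}\|_{C^{3/2}(D(x,1))}^p\le c_p\qquad\text{for }t\ge5, \tag{4.1}$$

where $c_p$ depends only on $p$ and $P$.

**Proposition 4.1.** *The marginal of a stationary solution solves Problem A.*

**Proof.** By (4.1), $\Phi_5=Z_5+v_5$ is a coupling as in (1.2), so $\mu\in\mathcal M$. In particular $\mathcal LF\in L^1(\mu)$ for $F\in\mathrm{Cyl}$. Itô's formula gives $\int\mathcal LF\,\mathrm d\mu=\mathbb E[F(\Phi_2)-F(\Phi_1)]=0$. □

## 4.2 The dynamics produced by a Gibbs measure

**Lemma 4.2.** *Let $\nu$ be a probability measure that is quasi-invariant under shifts by $C_c^\infty$. Suppose that it satisfies (1.3) with drift $A\varphi+\tilde N(\varphi)$, and that $\|\varphi\|_x$ and $\|\tilde N\|_x$ have all moments under $\nu$, uniformly in $x$. Then there is a reversible process with marginal $\nu$ as in Definition 2.2, with $N$ replaced by $\tilde N$.*

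**Proof.** The measure $\nu$ has full support in a polynomially weighted space $H^{-2}$. The functions $\varphi(f)$ and the logarithmic derivatives along $f\in C_c^\infty$ belong to $L^2(\nu)$. Under these conditions, [AR91] shows that the form $\int\|\nabla F\|^2\mathrm d\nu$ is closable and is associated with a conservative $\nu$-symmetric diffusion $\Phi$. Started from $\nu$, this diffusion satisfies

$$\Phi_t(f)=\Phi_0(f)-\int_0^t\langle A\Phi_{t'}+\tilde N(\Phi_{t'}),f\rangle\,\mathrm dt'+\sqrt2\,W_t(f)$$

for a cylindrical Wiener process $W$.

As in [RZZ17], we subtract the linear solution $Z$, started here from an independent GFF. The difference is

$$v_t=e^{-tA}(\Phi_0-Z_0)-\int_0^te^{-(t-t')A}\tilde N(\Phi_{t'})\,\mathrm dt'.$$

By stationarity, $\tilde N(\Phi)$ is locally $L^p$ in time with values in a weighted space $C^{-\kappa}$, for every $p<\infty$. The smoothing of the heat semigroup gives $v\in C((0,\infty);C^1_{\rm loc})$. □

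**Proposition 4.3.** *Every Gibbs measure belongs to $\mathcal M$.*

**Proof.** Let $D=D_n$. Since $g_D$ is $\mathcal F^D$-measurable modulo $\gamma$, it is a limit in $L^1(e^{-V_D}\gamma)$ of functions $e^J$ with $J\in\mathrm{Cyl}(\mathbb R^2\setminus\bar D)$. Choose $J$ so that the probability measure $\nu_n\propto e^{J-V_D}\gamma$ is within $1/n$ of $\mu$ in total variation on $\mathcal F_D$.

Lemma 4.2 applies to $\nu_n$ with $\tilde N=1_DN-\nabla J$. Indeed, the density of $\nu_n$ lies in every $L^p(\gamma)$. The usual moment bounds for Wick powers also hold for $1_D{:}Z^k{:}$, whose covariance kernel is dominated by $k!\,C(x,y)^k$.

The resulting remainder solves the equation of Definition 2.2 inside $D_n$. Evaluating at time $5$, we obtain $Z^n+v^n\sim\nu_n$, where $Z^n\sim\gamma$ and $v^n$ obeys the bound (4.1) for $|x|\le n-3$. The pairs $(Z^n,v^n)$ are tight in $H^{-1}_{\rm loc}\times C^1_{\rm loc}$. Any limit point is a coupling for $\mu$ that satisfies (1.2). □

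**Proof of Theorem 1.1.** Proposition 4.1 gives i ⇒ ii, Theorem 3.1 gives ii ⇒ iii, and Theorem 2.3 gives iii ⇒ iv. A Gibbs measure lies in $\mathcal M$ by Proposition 4.3, so it satisfies (1.3) and (2.6) by Theorem 2.3. Lemma 4.2 then gives v. Finally, v ⇒ i is trivial. □

# 5 Translation invariance via rotations of the free field

Let $\mu$ be Gibbs, let $\varphi=Z+v$ be a coupling given by Proposition 4.3, and fix $a\in\mathbb R^2$. In this section $L$ is large, and constants do not depend on $L$. We set $D=(-2L,2L)^2$ and $p=2q$. For an operator $G$, let $|||G|||$ be the larger of its norms on $H^1$ and on $W^{1,p}$.

## 5.1 An orthogonal approximation of the translation

Choose a smooth divergence-free vector field $\mathbf a$, compactly supported in $D_1$ and equal to $a$ on $D(0,\frac12)$. Let $\Theta_\pm$ be the flow of $\mathbf a(\cdot/L)$ at time $\pm1$. These maps preserve area. They equal $x\mapsto x\pm a$ on $D(0,L/4)$ and the identity outside $D(0,L)$.

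Put $U_\pm f=f\circ\Theta_\pm$. A change of variables gives

$$\|U_\pm f\|_{H^1}^2=\|f\|_{H^1}^2+\langle\nabla f,M_\pm\nabla f\rangle,\qquad M_\pm=\pm L^{-1}(\nabla\mathbf a+\nabla\mathbf a^{\top})(\cdot/L)+O(L^{-2}),$$

with a uniform error.

Let $\Pi$ be the orthogonal projection of $H^1$ onto $H_0^1(D)$. Let $K_\pm f\in H_0^1(D)$ be the solution of $AK_\pm f=-\operatorname{div}(M_\pm\nabla\Pi f)$ in $D$. On $H^1_0(D)$ we have $U_\pm^*U_\pm=1+K_\pm$. Hence

$$O_\pm=U_\pm(1+K_\pm)^{-1/2}\Pi+(1-\Pi)$$

is orthogonal on $H^1$. Passing to the inverse operator inverts the orthogonal polar factor, so $O_-=O_+^{-1}$. We write $O_\pm=U_\pm G_\pm$, where

$$G_\pm=(1+K_\pm)^{-1/2}+(U_\mp-1)(1-\Pi).$$

**Lemma 5.1.** *We have $G_\pm=1\pm L^{-1}S_1+L^{-2}S_2$ with $|||S_1|||+|||S_2|||\lesssim1$.*

**Proof.** The solution of $Af=g_0+\operatorname{div}g$ in $D$ with zero boundary values satisfies $\|f\|_{W^{1,p}}\lesssim\|g_0\|_{L^p}+\|g\|_{L^p}$, uniformly in $L$. Indeed, odd reflection reduces this to a torus, where it follows from the Mikhlin theorem by transference. The same holds with exponent $2$. Therefore

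$$|||\Pi|||\lesssim1,\qquad|||K_\pm|||\lesssim L^{-1},\qquad|||K_++K_-|||\lesssim L^{-2}.$$

The power series gives $(1+K_\pm)^{-1/2}=1-\frac12K_\pm+O(L^{-2})$.

The function $h=(1-\Pi)f$ solves $Ah=0$ in $D$. By the mean value property for $A$, its $C^1$ norm on $D(0,L)$ is at most a multiple of $e^{-L/2}$ times its $L^2$ or $L^p$ norm. Since $U_\mp-1$ acts only in $D(0,L)$, we get $|||(U_\mp-1)(1-\Pi)|||\lesssim L^{-2}$. Now take $S_1=\frac L2(G_+-G_-)$ and $S_2=\frac{L^2}2(G_++G_--2)$. □

In the notation (2.4), extend $O_\pm$ to fields by

$$O_\pm\varphi=\varphi+\sum_j\xi_j(\varphi)(O_\pm-1)e_j .$$

The series converges in $H^{-1}$ almost surely, under $\gamma$ and under $\mu$. The maps $O_\pm$ preserve $\gamma$, are almost surely inverse to each other, and do not change the field outside $\bar D$.

Let $\chi$ be a cutoff with uniformly bounded derivatives, equal to $1$ near $\bar D$ and supported within distance $1$ of $D$. With $\bar v=\chi v$,

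$$O_\pm\varphi=O_\pm Z+v+(O_\pm-1)\bar v . \tag{5.1}$$

## 5.2 The entropy cost

**Proposition 5.2.** *We have $\mathrm{Ent}((O_+)_*\mu\mid\mu)\lesssim1$.*

**Proof.** *Step 1.* Apply Definition 2.1 in a domain $D'\Supset D$. The density of $\mu$ on $\mathcal F_{D'}$ is $e^{-V_D}$ times an $\mathcal F^D$-measurable factor, which $O_\pm$ leave unchanged. Since $D'$ is arbitrary, $(O_\pm)_*\mu=\exp(V_D-V_D\circ O_\mp)\,\mu$. Hence

$$\sum_\pm\mathrm{Ent}((O_\pm)_*\mu\mid\mu)=\mathbb E[V_D(O_+\varphi)+V_D(O_-\varphi)-2V_D(\varphi)]. \tag{5.2}$$

Both entropies are nonnegative, so it suffices to bound the right side.

*Step 2.* For a bounded operator $G$ on $H^1$ and $g\in H^1$, let $\langle W_k^G,g\rangle$ be the multiple Wiener integral, with respect to $Z$, of the Hilbert–Schmidt form

$$(f_1,\dots,f_k)\longmapsto\int_Dg\,Gf_1\cdots Gf_k\,\mathrm dx\qquad\text{on }(H^1)^k.$$

For $G=1$ or $G=O_\pm$ we have $W^G_k=1_D{:}(GZ)^k{:}$. Composition with $G$ multiplies the Hilbert–Schmidt norm by at most the $k$-th power of its operator norm. Summing over an orthonormal basis of functions $g$, we find, for $|||G|||\lesssim1$,

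$$\mathbb E\|W_k^G\|_{H^{-1}}^2\lesssim\int_D\int_DC(x,y)^{k+1}\,\mathrm dx\,\mathrm dy\lesssim L^2 .$$

For $j\le q$, (1.2) gives

$$\mathbb E\|\chi(G\bar v)^j\|_{H^1}^2\lesssim L^2+\mathbb E\|G\bar v\|_{W^{1,p}}^p\lesssim L^2 .$$

Write $P(x+y)=\sum p_{kj}x^ky^j$, and define

$$\mathcal V(G)=\sum_{k,j}p_{kj}\langle W_k^G,\chi(G\bar v)^j\rangle .$$

The two bounds show that $\mathbb E|\mathcal V(G)|\lesssim L^2$ whenever $|||G|||\lesssim1$.

*Step 3.* By (2.1), (5.1) and $W^{1,p}\subset C^{1/2}$, we have $V_D(\varphi)=\mathcal V(1)$ and $V_D(O_\pm\varphi)=\mathcal V(O_\pm)$. The maps $\Theta_\pm$ preserve $D$ and area, and $U_\pm$ is multiplicative. Therefore $\langle W_k^{U_\pm G},U_\pm g\rangle=\langle W_k^G,g\rangle$, and $\mathcal V(O_\pm)=\mathcal V(G_\pm)$.

The function

$$\mathfrak p(\alpha,\beta)=L^{-2}\,\mathbb E\,\mathcal V(1+\alpha S_1+\beta S_2)$$

is a polynomial of degree at most $q$. By Step 2 and Lemma 5.1 it is bounded on $[-1,1]^2$ uniformly in $L$, so its coefficients are bounded too. The right side of (5.2) equals

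$$L^2\big(\mathfrak p(L^{-1},L^{-2})+\mathfrak p(-L^{-1},L^{-2})-2\mathfrak p(0,0)\big).$$

The constant term and the terms odd in $\alpha$ cancel, so this is $O(1)$. □

## 5.3 Limit as $L\to\infty$

**Proof of Theorem 1.2.** Write $\varphi^a=\varphi(\cdot+a)$. Let $f\in C_c^\infty$ and $f_a=f(\cdot-a)$. For large $L$, (5.1) gives

$$(O_+\varphi)(f)-\varphi^a(f)=Z\big((G_+-1)'f_a\big)+\langle(G_+-1)\bar v,f_a\rangle,$$

where the prime denotes the transpose on $H^{-1}$. By Lemma 5.1, the two terms have $L^p(\Omega)$ norms $O(L^{-1})$ and $O(L^{-1+2/p})$. So $(O_+\varphi)(f)\to\varphi^a(f)$ in probability.

Let $E$ belong to the tail $\sigma$-field $\mathcal T=\bigcap_n\mathcal F^{D_n}$. Then $1_E(O_+\varphi)=1_E(\varphi)$. By Proposition 5.2, the law of $(O_+\varphi,1_E(\varphi))$ has bounded entropy relative to the law of $(\varphi,1_E(\varphi))$. Encode fields by countably many test functions, and use the lower semicontinuity of entropy. We obtain

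$$\mathrm{Law}(\varphi^a,1_E(\varphi))\ll\mathrm{Law}(\varphi,1_E(\varphi)).$$

The measure on the right is carried by the graph of $1_E$. Hence $1_E(\varphi^a)=1_E(\varphi)$ almost surely. Thus $\mu$ and its translate, which is also Gibbs, agree on $\mathcal T$.

For $F\in\mathrm{Cyl}$, the function $F_\infty=\limsup_n\pi_{D_n}F$ is $\mathcal T$-measurable. By (2.5) and backward martingale convergence, $\int F\,\mathrm d\nu=\int F_\infty\,\mathrm d\nu$ for every Gibbs measure $\nu$. So $\mu$ equals its translate. □

**Proof of Corollary 1.3.** We use the following result of [MW17], in the form given in [BDW25, Section 2]. For each initial datum in a polynomially weighted space $C^{-\alpha}$, with $\alpha>0$ small, the equation has a pathwise unique solution whose remainder is bounded, locally in time, in a polynomially weighted Hölder space. A different choice of Wick constant only shifts $r$.

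Start this solution from an invariant measure. By the smoothing of the heat semigroup it is a stationary solution in the sense of Definition 2.2. So the measure is Gibbs and translation invariant.

Conversely, a Gibbs measure is the marginal of a reversible stationary solution. By (4.1), the remainder of this solution grows more slowly than any power of $|x|$, locally uniformly in $t\ge5$. By pathwise uniqueness, it coincides from time $5$ on with the solution of [MW17]. The measure is therefore reversible, and in particular invariant, for the semigroup.

The last assertion follows because there is exactly one invariant measure in the high temperature phase [BDW25, Theorem 1.1]. □

# Appendix A Local estimates for the remainder equation

Bounds that do not depend on initial or boundary data are due to Moinat and Weber [MoW20]; see [BDW25] for $\varphi^4_2$. We give a proof for general $q$ by a blow-up argument in the manner of [PQS07]. Let $\mathcal Q_r=(-r^2,0]\times D(0,r)$.

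**Lemma A.1.** *Let $c>0$, and let $v\in C([-4,0];C^1(\bar D_2))$ solve*

$$(\partial_t-\Delta)v=-c\,v^{q-1}+\sum_{j=0}^{q-2}a_jv^j\quad\text{in }\mathcal Q_2 .$$

*Put $M=1+\max_j\sup_t\|a_j(t)\|_{C^{-\kappa}(D_3)}$. Then*

$$\sup_{-1\le t\le0}\|v(t)\|_{C^{3/2}(D_1)}\lesssim M^{k},$$

*where $k$ and the constant depend only on $q$ and $c$.*

**Proof.** *Step 1.* Suppose that $|v|\le K$ on $\mathcal Q_{3/2}$, with $K\ge1$. Let $S(r)$ be the parabolic $C^{3/2}$ norm of $v$ on $\mathcal Q_r$. The right side of the equation is bounded in $C^{-\kappa}$, and $2-\kappa>\frac32$. So $S(r)$ is finite for $r<2$ by the interior Schauder estimate.

Combine that estimate with the product bound on $C^{-\kappa}\times C^{1/2}$, and interpolate $C^{1/2}$ between $L^\infty$ and $C^{3/2}$. For some fixed $k_0$ this gives

$$S(r)\lesssim(r'-r)^{-k_0}MK^q(1+S(r'))^{1/3},\qquad1\le r<r'\le\tfrac32 .$$

Iterating along $r_i=\frac32-2^{-i-1}$ bounds $S(1)$ by a multiple of a power of $MK$.

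*Step 2.* We claim that $\sup_{\mathcal Q_{3/2}}|v|\lesssim M^2$. Otherwise there are solutions $v_i$ with $\sup_{\mathcal Q_{3/2}}|v_i|\ge iM_i^2$. Let $\delta(t,x)=2-\max(|x|,\sqrt{|t|})$, and choose $z_i=(t_i,x_i)$ maximizing $\delta^{2/(q-2)}|v_i|$ on $\mathcal Q_2$. Put

$$K_i=|v_i(z_i)|,\qquad\ell_i=K_i^{-(q-2)/2}.$$

Then $K_i\gtrsim iM_i^2$ and $\delta(z_i)/\ell_i\to\infty$. By maximality, $|v_i|\le2K_i$ on $z_i+\mathcal Q_{\delta(z_i)/2}$.

The functions $w_i(t,x)=K_i^{-1}v_i(t_i+\ell_i^2t,\,x_i+\ell_ix)$ solve equations of the same form, with the same $c$. On discs of fixed radius, their lower order coefficients have $C^{-\kappa}$ norms

$$\lesssim K_i^{-1}\ell_i^{-\kappa}M_i\le K_i^{-1/2}M_i\longrightarrow0 .$$

By Step 1, a subsequence converges locally uniformly to a bounded solution $w$ of

$$(\partial_t-\Delta)w=-c\,w^{q-1}\quad\text{on }(-\infty,0]\times\mathbb R^2,$$

with $|w(0,0)|=1$. Compare $\pm w$ with spatially constant solutions started at time $-t$, and let $t\to\infty$. This gives $w=0$, a contradiction. The claim and Step 1 prove the lemma. □
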